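\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}

\def\fg{{\mathfrak{g}}}
\def\fh{{\mathfrak{h}}}
\def\fs{{\mathfrak{s}}}
\def\ft{{\mathfrak{t}}}
\def\hg{{\widehat{\fg}}}
\def\BC{{\mathbb{C}}}
\def\BF{{\mathbb{F}}}
\def\BV{{\mathbb{V}}}
\def\BZ{{\mathbb{Z}}}
\def\CJ{{\mathcal{J}}}
\def\CM{{\mathcal{M}}}
\def\CR{{\mathcal{R}}}
\def\CU{{\mathcal{U}}}
\def\CW{{\mathcal{W}}}
\def\CX{{\mathcal{X}}}
\def\bv{{\mathbf{v}}}
\def\bw{{\mathbf{w}}}
\def\wU{{\widehat{U}}}
\def\gr{\operatorname{gr}}
\def\vac{{|0\rangle}}

\begin{document}

\title{$W$--algebras for affine Yangians of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any simple Lie algebra $\fg$ of rank at least $2$, we define a vertex algebra $\CW_\infty(\fg)$ by generators and relations, and prove that it is freely generated by one copy of $\fg \oplus \BC$ in each positive conformal weight. The affine Yangian of $\fg$ is a dense subalgebra of its algebra of modes, and the two have the same positive energy modules. We obtain the PBW theorem for these affine Yangians, including the non-simply-laced ones, and an AGT correspondence for ALE spaces of types $D$ and $E$.
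\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Fix a simple complex Lie algebra $\fg$ of rank $\ell \geq 2$, and let $Y$ be the Yangian of the untwisted affine Lie algebra $\hg$.

In type $A$, affine Yangians and quantum toroidal algebras are algebras of modes of $W$--algebras. For $\mathfrak{gl}_1$, this underlies the proofs of the AGT correspondence in \cite{MO, SV}. For $\mathfrak{gl}_n$, the relevant $W$--algebras are those of rectangular nilpotents (\cite{GRZ, U}). In the deformed setting, Negu\c{t} (\cite{N}) presents a completed half of the quantum toroidal algebra by an infinite tower of matrix-valued currents, maps these currents to tensor powers of a quantum affine algebra, and lets them act on moduli spaces of sheaves.

The $\mathfrak{gl}_n$ constructions use a Miura transformation, which is a product of matrices whose factors are evaluation homomorphisms. Outside type $A$, one has neither matrix multiplication nor evaluation homomorphisms to enveloping algebras. We will show that the correspondence between affine Yangians and $W$--algebras nevertheless holds for every $\fg$.

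In Definition \ref{def:w}, we introduce a vertex algebra $\CW = \CW_\infty(\fg)$. It is generated by the currents $J(a)$ of $\hg$ at a central level $K$, a Heisenberg field $\phi$, and fields $T(a)$ of weight $2$, where $a \in \fg$. Let $L = L_1(\fg)$ be the simple affine vertex algebra of level $1$, and $\pi$ the Heisenberg vertex algebra of rank $1$.

\begin{theorem}
\label{thm:1}
The vertex algebra $\CW$ is freely generated over $\BC[K]$ by one copy of $\fg \oplus \BC$ in each conformal weight $1,2,3,\dots$ It has a coassociative coproduct, and Miura homomorphisms:
\begin{equation}
\label{eqn:miura intro}
\mu_r : \CW \longrightarrow (L \otimes \pi)^{\otimes r}, \qquad r \geq 0
\end{equation}
whose kernels have trivial intersection.
\end{theorem}

\noindent Let $\CU$ be the algebra of modes of $\CW$, completed in the topology of pointwise convergence on all $\CW$--modules. A module has positive energy if it has a compatible $\BZ$--grading which is bounded below. Our main result is the following.

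\begin{theorem}
\label{thm:2}
There is an injective homomorphism $\Phi : Y \rightarrow \CU$ with dense image. It induces an equivalence between the categories of positive energy modules of $\CW$ and of $Y$.
\end{theorem}

\noindent The proof also determines the size of $Y$, with respect to its loop filtration.

\begin{theorem}
\label{thm:3}
We have $\gr Y \cong U(\ft)$, where $\ft$ is the universal central extension of $\fg[t^{\pm 1},u]$.
\end{theorem}

\noindent Now let $\fg$ be simply-laced, and let $\Gamma \subset SL_2(\BC)$ be the corresponding finite subgroup. Let $H_\bw$ be the localized equivariant homology of the quiver varieties of $\hg$ with framing $\bw$ (see Section \ref{sec:agt}). For $\bw = r\Lambda_0$, these are the moduli spaces of rank $r$ instantons on the ALE space $\BC^2/\Gamma$ with trivial holonomy at infinity.

\begin{theorem}
\label{thm:4}
The vertex algebra $\CW$ acts on $H_\bw$ for every $\bw$. For $\bw = r\Lambda_0$, the action is irreducible, it factors through $\CW_r = \mu_r(\CW)$, and:
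\begin{equation}
\label{eqn:agt}
H_{r\Lambda_0} \cong (L \otimes F_{z_1}) \otimes \dots \otimes (L \otimes F_{z_r})
\end{equation}
Here $F_z$ is the Fock module of $\pi$ with zero mode $z$, and $z_1,\dots,z_r$ are the equivariant parameters of the framing, up to constant shifts. The vertex algebra $\CW_r$ is conformal, of central charge:
\begin{equation}
\label{eqn:c}
c = r(\ell+1) + \frac {4(r^3-r)}{|\Gamma|}
\end{equation}
\end{theorem}

\subsection{} For simply-laced $\fg$, Theorem \ref{thm:3} is due to \cite{GRW, YZ}; to our knowledge, it is new in types $B$, $C$, $F$, $G$. The paper \cite{GRW} deduces it from tensor products of vertex representations, and we follow that strategy. What is new is a supply of level $1$ modules in all types, given by the formula $T(a) = \phi J(a)$. Our relation \eqref{eqn:rel 4} is a vertex algebra version of Drinfeld's cubic relation (\cite{D}). We pass from it to the current presentation of $Y$ by the method of \cite{GNW}, and our coproduct is a local form of theirs.

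For cyclic $\Gamma$, the AGT vertex algebra was proposed in \cite{BBFLT, NT}, and \eqref{eqn:c} extends the central charge of \cite{NT} at $\epsilon_1 = \epsilon_2$. Vertex algebras are expected for general four-manifolds (\cite{FG}), and Theorem \ref{thm:4} supplies them for the ALE spaces of types $D$ and $E$.

For $\fg = D_4, E_6, E_7, E_8$, we also construct Miura homomorphisms in which $L$ is replaced by the simple affine vertex algebra of level $-\frac {h^\vee}6-1$, studied in \cite{AM, BLLPRR}. We regard their images as exceptional analogues of rectangular $W$--algebras.

We work at the level of Yangians, and do not construct the $q$--deformation of $\CW$ which would extend \cite{N} literally. We do not treat the second parameter of the affine Yangian which exists in type $A$, and we do not determine the kernel of an individual map $\mu_r$.

\section{The vertex algebra}

\subsection{}
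\label{sub:notation}

Normalize the invariant form by $(\theta,\theta) = 2$, where $\theta$ is the highest root, and use it to identify the Cartan subalgebra $\fh$ with $\fh^*$. The letter $e$ will run over an orthonormal basis of $\fg$. We have $\hg = \fg[t^{\pm 1}] \oplus \BC K$, and we write $a_n = at^n$. For the real roots $\beta$ of $\hg$, choose root vectors with $(x_\beta,x_{-\beta}) = 1$.

We write $[Z_\lambda Z'] = \sum_{n \geq 0} \frac {\lambda^n}{n!} Z_{(n)}Z'$. If $Z$ has conformal weight $d$, its modes are $Z_n = Z_{(n+d-1)}$. Modules are not assumed to be graded unless we say so.

Let $\CX \subset \wedge^2 \fg$ be the span of the elements $a \wedge b$ with $[a,b] = 0$. By \cite{Ko}, it is the sum of the irreducible modules with highest weight vectors $x_\theta \wedge x_{\theta - \alpha}$, where $\alpha$ runs over the simple roots with $(\alpha,\theta) = 1$. There is one such root, except in type $A$, where there are two which are exchanged by the diagram automorphism. Thus $\CX$ is irreducible under $\operatorname{Aut}(\fg)$, and it is generated by $\wedge^2 \fh$ as a $\fg$--module. In particular, a $\fg$--equivariant identity on $\CX$ may be checked for $a,b \in \fh$.

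Define the following constant, where the sum is over positive roots of $\fg$:
\begin{equation}
\label{eqn:gamma}
\gamma = - \frac 1{4\ell(\ell-1)} \sum_{\alpha,\beta > 0} (\alpha,\beta) \Big[ (\alpha,\alpha)(\beta,\beta) - (\alpha,\beta)^2 \Big]
\end{equation}
Group the terms according to the plane spanned by $\alpha$ and $\beta$. Root subsystems of types $A_1 \times A_1$, $A_2$, $B_2$, $G_2$ contribute $0$, $6$, $4$, $\frac {80}9$ to the sum, up to a positive scaling. Hence $\gamma \neq 0$.

For $a \wedge b \in \CX$, we will use two elements of weight $3$ in the affine vertex algebra. The first one, denoted by $C(a,b)$, is the image of the cubic polynomial:
\begin{equation}
\label{eqn:cubic}
\xi \mapsto \frac 16 \Big(\xi, \big[ [a,\xi],[b,\xi] \big] \Big)
\end{equation}
under the symmetrization map $S^3\fg \rightarrow U(\fg t^{-1})\vac$. The second one is:
$$
E(a,b) = a_{-2}b_{-1} \vac - b_{-2} a_{-1} \vac
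$$

\begin{definition}
\label{def:w}
Let $\CW = \CW_\infty(\fg)$ be the vertex algebra generated by a central element $K$ with $\partial K = 0$, a field $\phi$, and fields $J(a)$, $T(a)$ which are linear in $a \in \fg$. We require $[T(a)_\lambda T(b)]$ to have degree at most $3$ in $\lambda$, and we impose:
\begin{align}
&[J(a)_\lambda J(b)] = J([a,b]) + \lambda (a,b) K, \qquad [J(a)_\lambda \phi] = 0 \label{eqn:rel 1} \\
&[J(a)_\lambda T(b)] = T([a,b]) + \lambda (a,b) \phi \label{eqn:rel 2} \\
&[\phi_\lambda \phi] = \gamma \lambda K, \qquad [\phi_\lambda T(a)] = \gamma \lambda J(a) \label{eqn:rel 3} \\
&[T(a)_\lambda T(b)] - [T(b)_\lambda T(a)] = C(a,b) \qquad \text{if } [a,b] = 0 \label{eqn:rel 4}
\end{align}
\end{definition}

\noindent Thus $\CW$ is a quotient of a free vertex algebra with given orders of locality (\cite{R}). It is graded by giving $K,J,\phi,T$ the conformal weights $0,1,1,2$.

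\subsection{} Consider the following elements of $\CW \otimes \CW$:
$$
\Omega(a) = \sum_e J(e) \otimes J([a,e]), \qquad N(a) = \frac {\Omega(a) + K \otimes \partial J(a) - \partial J(a) \otimes K}2
$$

\begin{proposition}
\label{prop:coproduct}
There is a coassociative homomorphism $\Delta : \CW \rightarrow \CW \otimes \CW$, for which $K$, $J(a)$, $\phi$ are primitive and:
$$
\Delta(T(a)) = T(a) \otimes 1 + 1 \otimes T(a) + N(a)
$$
\end{proposition}

\begin{proof} Relations \eqref{eqn:rel 1}, \eqref{eqn:rel 3} and the bound on the degree in $\lambda$ are clearly preserved. We have:
$$
[\Delta(J(a))_\lambda \Omega(b)] = \Omega([a,b]) + \lambda \Big( J([a,b]) \otimes K - K \otimes J([a,b]) \Big)
$$
The last term is cancelled by the derivative terms in $N(b)$. Therefore:
\begin{equation}
\label{eqn:n equivariant}
[\Delta(J(a))_\lambda N(b)] = N([a,b])
\end{equation}
which implies that \eqref{eqn:rel 2} is preserved.

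We check \eqref{eqn:rel 4} for $a,b \in \fh$. An expression will be called symmetric if it is unchanged by $a \leftrightarrow b$; such expressions do not contribute to \eqref{eqn:rel 4}. Note that:
$$
\Omega(b) = \sum_\beta \beta(b) J(x_{-\beta}) \otimes J(x_\beta)
$$
with the sum over the roots of $\fg$. By \eqref{eqn:rel 2}, the bracket of $T(a)$ with $J(x_\beta)$ is $\beta(a) T(x_\beta)$, and its bracket with $J(b)$ is proportional to $(a,b)$. Hence the brackets of $T(a) \otimes 1$ and $1 \otimes T(a)$ with $N(b)$ are symmetric. It remains to prove that:
\begin{equation}
\label{eqn:nn}
[N(a)_\lambda N(b)] - [N(b)_\lambda N(a)] = \Delta(C) - C \otimes 1 - 1 \otimes C
\end{equation}
where $C = C(a,b)$. The brackets which involve a derivative term of $N$ are symmetric, for the same reason as above. For $n \geq 0$, we have:
$$
\Omega(a)_{(n)} \Omega(b) = \sum_{m+m' = n-1} \sum_{\alpha,\beta} \alpha(a)\beta(b) \cdot (x_{-\alpha})_m (x_{-\beta})_{-1} \vac \otimes (x_\alpha)_{m'} (x_\beta)_{-1} \vac
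$$
The terms with $\max(m,m') \geq 2$ vanish. The terms with $\max(m,m') = 1$ require $\beta = -\alpha$, so they are symmetric. The term $m=m'=0$ is:
\begin{equation}
\label{eqn:symmetric term}
\sum_{\alpha,\beta} \alpha(a)\beta(b) J([x_{-\alpha},x_{-\beta}]) \otimes J([x_\alpha,x_\beta])
\end{equation}
which is symmetric as well. This leaves $n = 0$ and $\{m,m'\} = \{0,-1\}$. If we symmetrize the quadratic factors in these two terms, we make an error equal to half of the derivative of \eqref{eqn:symmetric term}, and we obtain the symmetrization of the polynomial:
\begin{equation}
\label{eqn:polarization}
\Big(\xi_1, \big[ [a,\xi_2],[b,\xi_2] \big] \Big) + \Big(\xi_2, \big[ [a,\xi_1],[b,\xi_1] \big] \Big)
\end{equation}
On triples of weights with sum zero, the function $\alpha(a)\beta(b) - \alpha(b)\beta(a)$ of the first two weights is totally antisymmetric. So is the form $(\xi,[\xi',\xi''])$, and hence their product is a symmetric trilinear form. It follows that if $c(\xi)$ denotes the polynomial \eqref{eqn:cubic}, then \eqref{eqn:polarization} equals $2\big(c(\xi_1+\xi_2) - c(\xi_1) - c(\xi_2)\big)$.

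The left-hand side of \eqref{eqn:nn} is $2 \cdot \frac 14$ times the symmetrization of \eqref{eqn:polarization}. Since symmetrization is a map of coalgebras, this proves \eqref{eqn:nn}. Coassociativity holds because $N(a)$ is bilinear in the primitive elements $J$ and $K$.
\end{proof}

\subsection{}
\label{sub:levels}

We will use the simple affine vertex algebras $L_k(\fg)$ in two cases:
\begin{enumerate}
\item $\fg$ is arbitrary and $k=1$;
\item $\fg$ is of type $D_4$, $E_6$, $E_7$ or $E_8$, and $k = -\frac {h^\vee}6 - 1$.
\end{enumerate}
Only the first case is needed for the theorems of the Introduction. For $a,b \in \fh$, the zero mode of $E(a,b)$ is:
\begin{equation}
\label{eqn:e zero}
E(a,b)_0 = 2\sum_{n > 0} n (a_{-n}b_n - b_{-n}a_n)
\end{equation}
This is non-zero on $\fh t^{-1}\vac$ when $a \wedge b \neq 0$, so $E : \CX \rightarrow L_k(\fg)$ is injective.

\begin{lemma}
\label{lem:proportional}
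In both cases, there is a scalar $\gamma'$ such that $C = \gamma' E$ in $L_k(\fg)$.
\end{lemma}

\begin{proof} Both maps commute with $\operatorname{Aut}(\fg)$, so it suffices to compare them on $x_\theta \wedge x_{\theta - \alpha}$. In case (1), both values have weight $\Lambda_0 + 2\theta - \alpha - 3\delta$. This is the image of $\Lambda_0 + (\theta - \alpha) - \delta$ under the translation by $\theta$ in the affine Weyl group. Since $\theta - \alpha$ is a root, that weight has multiplicity $1$, and we are done.

In case (2), write $S^2\fg = V(2\theta) \oplus \BC \oplus Q$. By a theorem of Kostant, the quadrics $\BC \oplus Q$ generate the ideal of the minimal nilpotent orbit. By \cite{AM}, the symmetrization of $Q$ vanishes in $L_k(\fg)$. The polynomial \eqref{eqn:cubic} vanishes on the minimal orbit, because $[\xi,[\xi,a]] \in \BC \xi$ there. As $\CX$ is not the adjoint representation, this polynomial lies in $\fg \cdot Q$. Hence $C$ agrees in $L_k(\fg)$ with an equivariant map from $\CX$ to $\fg t^{-2} \cdot \fg t^{-1}\vac \oplus \fg t^{-3}\vac$. Such a map is a multiple of $E$, since $\CX$ occurs once in $\fg \otimes \fg$.
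\end{proof}

\subsection{}
\label{sub:series}

Order the PBW monomials of $U(\hg)$ by non-decreasing mode index. Let $\wU$ be the algebra spanned by those possibly infinite sums of PBW monomials which are homogeneous in $t$ and have bounded length. It acts on every smooth $\hg$--module. For $a \in \fh \oplus \BC K$, let:
\begin{equation}
\label{eqn:v}
v(a) = \frac 12 \sum_{\beta > 0} \beta(a) x_{-\beta} x_\beta \in \wU
\end{equation}
where the sum is over the positive real roots of $\hg$. If $Z(a)$ are operators such that $[x_\beta, Z(a)] = \beta(a) Z_\beta$ for all real $\beta$, with $Z_\beta$ independent of $a$, then clearly:
\begin{equation}
\label{eqn:cross terms}
[v(a),Z(b)] = [v(b),Z(a)]
\end{equation}

\begin{proposition}
\label{prop:vv}
For $a,b \in \fh$, we have $[v(a),v(b)] = - \frac 12 C(a,b)_0$ in $\wU$.
\end{proposition}

\begin{proof} Let $D = [v(a),v(b)]$, and define:
$$
\Omega_+(a) = \sum_{\beta > 0} \beta(a) x_{-\beta} \otimes x_\beta, \qquad \Omega_-(a) = \sum_{\beta > 0} \beta(a) x_{\beta} \otimes x_{-\beta}
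$$
Since $\Omega(a)_0 = \Omega_+(a) - \Omega_-(a)$, we have for either sign:
\begin{equation}
\label{eqn:triangular}
\Delta(v(a)) \pm N(a)_0 = v(a) \otimes 1 + 1 \otimes v(a) \pm \frac {a \otimes K - K \otimes a}2 + \Omega_\pm(a)
\end{equation}
Take the commutator of this identity with the same identity for $b$. By \eqref{eqn:n equivariant} and \eqref{eqn:cross terms}, the left-hand side gives $\Delta(D) + [N(a)_0,N(b)_0]$, which does not depend on the sign. The right-hand side gives $D \otimes 1 + 1 \otimes D$, plus terms whose second tensor factor has strictly positive weight for the sign $+$, and strictly negative weight for the sign $-$. These extra terms must therefore vanish.

By \eqref{eqn:nn}, the commutator $[N(a)_0,N(b)_0]$ is half of the zero mode of $\Delta(C) - C \otimes 1 - 1 \otimes C$. We conclude that $D + \frac 12 C_0$ is primitive. Being of weight zero, it lies in $\fh \oplus \BC K$.

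Now apply this element to the extremal weight vectors of $L_1(\fg)$. They are killed by $D$, because their weight spaces are one-dimensional. They are killed by $C_0$, because of Lemma \ref{lem:proportional} and \eqref{eqn:e zero}. The extremal weights span the dual of $\fh \oplus \BC K$, so $D + \frac 12 C_0 = 0$.
\end{proof}

\noindent Let $\pi^{(k)}$ be the Heisenberg vertex algebra with $[\phi_\lambda \phi] = \gamma k \lambda$, and let $\pi = \pi^{(1)}$.

\begin{proposition}
\label{prop:evaluation}
In both cases of Subsection \ref{sub:levels}, there is a homomorphism:
$$
\CW \rightarrow L_k(\fg) \otimes \pi^{(k)}, \qquad K \mapsto k, \quad J(a) \mapsto J(a), \quad \phi \mapsto \phi, \quad T(a) \mapsto \frac {\phi J(a)}k
$$
\end{proposition}

\begin{proof} Relations \eqref{eqn:rel 1}--\eqref{eqn:rel 3} are immediate. For $a,b \in \fh$, the only non-symmetric term of $[\phi J(a)_\lambda \phi J(b)]$ is $\gamma k \cdot a_{-2}b_{-1}\vac$. So \eqref{eqn:rel 4} states that $C = \frac \gamma k E$, and we must show that $\gamma' k = \gamma$ in Lemma \ref{lem:proportional}.

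Identify $\fh t^{-1} \vac$ with $\fh$. On this space:
$$
v(a) y = \frac 12 \sum_{\alpha > 0} \alpha(a) \alpha(y) \alpha, \qquad \frac 12 E(a,b)_0 \, y = k \Big( (b,y) a - (a,y) b \Big)
$$
where $\alpha$ runs over the positive roots of $\fg$. Proposition \ref{prop:vv} gives $[v(a),v(b)] = -\frac {\gamma'}2 E(a,b)_0$. Apply both sides to $y = b$, pair with $a$, and sum over $a$ and $b$ in an orthonormal basis of $\fh$. We obtain:
$$
\frac 14 \sum_{\alpha,\beta > 0} (\alpha,\beta) \Big[ (\alpha,\alpha)(\beta,\beta) - (\alpha,\beta)^2 \Big] = - \gamma' k \ell(\ell-1)
$$
which is the required equality, by \eqref{eqn:gamma}.
\end{proof}

\subsection{} Composing the iterated coproduct with Proposition \ref{prop:evaluation} gives homomorphisms $\CW \rightarrow (L_k(\fg) \otimes \pi^{(k)})^{\otimes r}$. For $k=1$, these are the maps \eqref{eqn:miura intro}; the map $\mu_0$ sends all the generators to $0$. Label the tensor factors by $p,q \in \{1,\dots,r\}$, and set $\beta_p = p - \frac {r+1}2$. Then:
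\begin{equation}
\label{eqn:miura}
\mu_r(T(a)) = \sum_{p} \Big( \phi_p J_p(a) + \beta_p \partial J_p(a) \Big) + \frac 12 \sum_{p < q} \Omega_{pq}(a)
\end{equation}

\section{The affine Yangian}

\subsection{} Let $x_i^\pm$ and $h_i = [x_i^+,x_i^-]$, for $0 \leq i \leq \ell$, be Chevalley generators of $\hg$ with $(x_i^+,x_i^-) = 1$. Let $(a_{ij})$ be the Cartan matrix, and write $\{x,y\} = xy+yx$.

\begin{definition}
\label{def:yangian}
The algebra $Y$ has generators $x^\pm_{i,m}$, $h_{i,m}$ for $m \geq 0$, and relations:
\begin{gather}
[h_{i,m},h_{j,n}] = 0, \quad [h_{i,0},x^\pm_{j,n}] = \pm (\alpha_i,\alpha_j) x^\pm_{j,n}, \quad [x^+_{i,m},x^-_{j,n}] = \delta_{ij} h_{i,m+n} \label{eqn:y 1} \\
[h_{i,m+1},x^\pm_{j,n}] - [h_{i,m},x^\pm_{j,n+1}] = \pm \tfrac 12 (\alpha_i,\alpha_j) \{h_{i,m},x^\pm_{j,n}\} \label{eqn:y 2} \\
[x^\pm_{i,m+1},x^\pm_{j,n}] - [x^\pm_{i,m},x^\pm_{j,n+1}] = \pm \tfrac 12 (\alpha_i,\alpha_j) \{x^\pm_{i,m},x^\pm_{j,n}\} \label{eqn:y 3} \\
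\operatorname{Sym}_{m_1,\dots,m_{1-a_{ij}}} [x^\pm_{i,m_1}, [ \dots, [x^\pm_{i,m_{1-a_{ij}}},x^\pm_{j,n}] \dots ]] = 0 \quad \text{if } i \neq j \label{eqn:y 4}
\end{gather}
\end{definition}

\noindent The loop filtration $Y_{\leq m}$ is defined by giving $x^\pm_{i,m}$ and $h_{i,m}$ degree $m$. The algebra $Y$ is also graded by the affine root lattice, and ``positive energy'' refers to the coefficient of $\alpha_0$. Let $\tilde{h}_{i,1} = h_{i,1} - \frac 12 h_{i,0}^2$. We will use two results of \cite{GNW}.

The first is their Theorem 2.13, whose hypotheses hold since $\ell \geq 2$. It states that $Y$ is presented by the generators with $m \in \{0,1\}$ and the following relations:
\begin{itemize}
\item those instances of \eqref{eqn:y 1} which only involve these generators;
\item the relation $[\tilde{h}_{i,1},x^\pm_{j,0}] = \pm (\alpha_i,\alpha_j) x^\pm_{j,1}$;
\item those instances of \eqref{eqn:y 3} and \eqref{eqn:y 4} in which $m$, $n$ and all the $m_s$ are $0$.
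\end{itemize}
The second is their Lemma 3.9. It provides quadratic elements $w_i^\pm \in \wU$, of weights $\pm \alpha_i$, such that:
\begin{equation}
\label{eqn:gnw}
\begin{gathered}
{}[v(h_i),x_j^\pm] = \pm (\alpha_i,\alpha_j) w_j^\pm, \qquad [w_i^+,x_j^-] = [x_i^+,w_j^-] = \delta_{ij} \left( v(h_i) - \tfrac 12 h_i^2 \right) \\
[w_i^\pm,x_j^\pm] - [x_i^\pm,w_j^\pm] = \mp \tfrac 12 (\alpha_i,\alpha_j) \{x_i^\pm,x_j^\pm\}
\end{gathered}
\end{equation}

\subsection{} Let $R = \BC[t^{\pm 1},u]$. By \cite{Ka}, the universal central extension of $\fg \otimes R$ is:
$$
\ft = (\fg \otimes R) \oplus \Omega^1_R/dR, \qquad [af,bg] = [a,b]fg + (a,b) \, g \, df
$$
Its center has a basis consisting of $K = t^{-1}dt$ and $u^m t^{n-1}dt$, for $m \geq 1$ and $n \in \BZ$. Let $\ft_m$ be the part of degree $m$ in $u$. Then $\ft_0 = \hg$, the $\hg$--module $\ft_1$ is generated by the elements $x_i^\pm u$, and $\ft$ is generated by $\ft_0$ and $\ft_1$. We write $h_iu = [x_i^+u,x_i^-]$.

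\begin{lemma}
\label{lem:spanning}
There is a graded surjection $U(\ft) \rightarrow \gr Y$, which sends $x_i^\pm u^m$ to the symbol of $x^\pm_{i,m}$.
\end{lemma}

\begin{proof} We adapt the argument of \cite{MRY}. Let $\fs$ be the Lie algebra defined by \eqref{eqn:y 1}--\eqref{eqn:y 4}, with the anticommutators replaced by $0$. Then $U(\fs)$ surjects onto $\gr Y$, and $\fs$ is a perfect Lie algebra which surjects onto $\fg \otimes R$. By the universal property of $\ft$, it suffices to show that the kernel of $\fs \rightarrow \fg \otimes R$ is central.

The Lie algebra $\fs$ is graded by the affine root lattice. By its triangular decomposition, each of its degrees is a non-negative or a non-positive combination of simple roots. Relation \eqref{eqn:y 3} implies that $[x^\pm_{i,m},x^\pm_{i,n}]$ depends only on $m+n$, and so it vanishes by antisymmetry. Hence the kernel is zero in the degrees $n\alpha_i$, for $n \neq 0$.

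The operators $\operatorname{ad} x^\pm_{i,0}$ are locally nilpotent, so the affine Weyl group permutes the degrees of the kernel. A degree outside $\BZ\delta$ has positive norm, so simple reflections decrease the absolute value of its height until it becomes a multiple of a simple root. Therefore the kernel lies in the degrees $\BZ\delta$. Its brackets with the generators $x^\pm_{i,m}$ lie in the kernel and have degrees outside $\BZ\delta$, so they vanish.
\end{proof}

\subsection{} Define a linear map:
$$
\CJ : \ft_1 \rightarrow \CU, \qquad \CJ(aut^n) = T(a)_n, \qquad \CJ(ut^{n-1}dt) = \phi_n
$$
In terms of modes, \eqref{eqn:rel 1} and \eqref{eqn:rel 2} state that $[a_m,\phi_n] = 0$ and:
$$
[a_m,T(b)_n] = T([a,b])_{m+n} + m(a,b)\phi_{m+n}
$$
In other words, $\CJ$ is a map of $\hg$--modules.

\begin{proposition}
\label{prop:phi}
There is a homomorphism $\Phi : Y \rightarrow \CU$, given by:
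$$
x^\pm_{i,0} \mapsto x_i^\pm, \quad h_{i,0} \mapsto h_i, \quad x^\pm_{i,1} \mapsto \CJ(x_i^\pm u) - w_i^\pm, \quad \tilde{h}_{i,1} \mapsto \CJ(h_iu) - v(h_i)
$$
Its image is dense.
\end{proposition}

\begin{proof} The following identities hold in $\ft$:
\begin{gather*}
[h_i,h_ju] = 0, \qquad [h_iu,x_j^\pm] = [h_i,x_j^\pm u] = \pm (\alpha_i,\alpha_j) x_j^\pm u \\
[x_i^+u,x_j^-] = [x_i^+,x_j^-u] = \delta_{ij} h_iu, \qquad [x_i^\pm u,x_j^\pm] = [x_i^\pm,x_j^\pm u]
\end{gather*}
Applying $\CJ$ and subtracting \eqref{eqn:gnw} gives all the relations of the short presentation, except for $[h_{i,1},h_{j,1}] = 0$.

The mode $\phi_0$ is central by \eqref{eqn:rel 1} and \eqref{eqn:rel 3}, and $v(K) = 0$. So the remaining relation amounts to:
$$
[T(a)_0 - v(a), T(b)_0 - v(b)] = 0 \qquad \text{for } a,b \in \fh
$$
The cross terms cancel by \eqref{eqn:cross terms}. We have $[T(a)_0,T(b)_0] = \frac 12 C(a,b)_0$ by \eqref{eqn:rel 4}, and $[v(a),v(b)] = -\frac 12 C(a,b)_0$ by Proposition \ref{prop:vv}. This proves the relation.

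The closure of the image contains $\wU$, hence the elements $\CJ(x_i^\pm u)$, hence all of $\CJ(\ft_1)$. It therefore contains the modes of all the generators of $\CW$.
\end{proof}

\section{Bases and modules}

\subsection{} The linear independence statements in this Section all follow from one fact about enveloping algebras. We write $\Delta^{(r)}$ for the $r$--fold coproduct of an enveloping algebra, and $\varepsilon = \Delta^{(0)}$ for its counit.

\begin{lemma}
\label{lem:separation}
Let $\mathfrak{a}$ be a Lie algebra, and let $\rho_i : U(\mathfrak{a}) \rightarrow M_i$ be linear maps whose restrictions to $\mathfrak{a}$ have no common kernel. Then the maps $(\rho_{i_1} \otimes \dots \otimes \rho_{i_r}) \circ \Delta^{(r)}$, for $r \geq 0$, have no common kernel.
\end{lemma}

\begin{proof} Suppose that $z \neq 0$ lies in the common kernel and has PBW degree $d$. Set $\rho_i' = \rho_i - \rho_i(1)\varepsilon$. Expanding the tensor product shows that $z$ is killed by all the maps $(\rho'_{i_1} \otimes \dots \otimes \rho'_{i_d}) \circ \Delta^{(d)}$. On the other hand, such a map sends $z$ to $d!$ times the image of its symbol under $\rho_{i_1} \otimes \dots \otimes \rho_{i_d}$. Hence the symbol is zero, a contradiction.
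\end{proof}

\subsection{}
\label{sub:twisted}

For a Laurent polynomial $f(t) = \sum f_nt^{-n}$, the substitution $u = f(t)$ defines a homomorphism $\ft \rightarrow \hg$, under which a $1$--form goes to its residue times $K$. Let $L_f$ be the pull-back of $L$ along this map.

The modules $L_f$ are jointly faithful on $\ft$. Indeed, $\hg$ acts faithfully on $L$, and a non-zero element of $R$ stays non-zero for some $f$. Moreover, the residues of the forms $f^mt^{n-1}dt$, together with the constant $1$, are linearly independent functions of $f$.

Given $f^{(1)},\dots,f^{(r)}$ and a parameter $s$, let $\CW$ act on $(L \otimes \pi)^{\otimes r}$ through $\mu_r$, but with the $n$--th mode of $\phi_p$ shifted by the scalar $s f^{(p)}_n$. This is again a $\CW$--module, because such shifts preserve the Heisenberg relations. By \eqref{eqn:miura}, the operators $\CJ(y)$, for $y \in \ft_1$, have degree at most $1$ in $s$. Their coefficient of $s$ is the action of $y$ on:
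\begin{equation}
\label{eqn:tensor}
L_{f^{(1)}} \otimes \dots \otimes L_{f^{(r)}}
\end{equation}
tensored with the identity of $\pi^{\otimes r}$.

\begin{proof}[Proof of Theorem \ref{thm:3}] The space $Y_{\leq m}$ acts on the modules above by polynomials of degree at most $m$ in $s$. Taking the coefficient of $s^m$ defines an action of $\gr Y$. Its pull-back to $U(\ft)$ is the action on \eqref{eqn:tensor}, since this is true on $\ft_0$ and $\ft_1$. By Lemma \ref{lem:separation}, these actions are jointly faithful on $U(\ft)$. Hence the surjection of Lemma \ref{lem:spanning} is injective.
\end{proof}

\noindent The same argument shows that every element of $Y$ with non-zero symbol acts non-trivially on some $\CW$--module. Thus $\Phi$ is injective.

\begin{proof}[Proof of Theorem \ref{thm:1}] Filter $\CW$ by giving degree $1$ to $T$ and $\phi$, and degree $0$ to $J$ and $K$. Filter $(L \otimes \pi)^{\otimes r}$ by the degree in the fields $\phi_p$. The associated graded spaces are vertex algebras. They are also $\gr Y$--modules by Proposition \ref{prop:phi}, and hence $\ft$--modules. The subspaces $\ft_0$ and $\ft_1$ act by the modes of the symbols of $J,K$ and $T,\phi$, respectively.

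Put $y = u/t$, and write $\ft = \ft_- \oplus \ft_+$. Here $\ft_+$ is spanned by the elements $ay^mt^n$ and $y^mt^ndt$ with $n \geq 0$, and $\ft_-$ by those with $n < 0$. The subalgebra $\ft_+$ is generated by $\fg[t]$ and $\fg y$. These act by the modes $a_n$ with $n \geq 0$ and $T(a)_{-1}$, all of which kill the vacuum. We therefore obtain a surjection:
\begin{equation}
\label{eqn:surjection}
\BV := U(\ft)/U(\ft)\ft_+ \cong U(\ft_-) \longrightarrow \gr \CW
\end{equation}
The vacuum module $\BV$ is a vertex algebra. It is freely generated over $\BC[K]$ by the elements $ay^mt^{-1}$ of weight $m+1$, for $m \geq 0$, and $y^mt^{-1}dt$ of weight $m$, for $m \geq 1$. The map \eqref{eqn:surjection} intertwines the generating fields of the two sides, so it is a homomorphism of vertex algebras.

Let $\rho$ be the composition of \eqref{eqn:surjection} with $\gr \mu_1$. By \eqref{eqn:miura}, the composition of \eqref{eqn:surjection} with $\gr \mu_r$ is $\rho^{\otimes r} \circ \Delta^{(r)}$. On $\gr (L \otimes \pi)$, the variable $y$ acts as the series $\sum_{n \geq 0} \phi_{-n-1}t^n$, and so:
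$$
\rho(ay^mt^{-n-1}) = \frac {\partial^n(\phi^mJ(a))}{n!}, \qquad \rho(y^mt^{-n-1}dt) = \frac {\partial^n (\phi^m)}{n!}
$$
Thus $\rho$ is injective on $\ft_-$. By Lemma \ref{lem:separation}, the map \eqref{eqn:surjection} is an isomorphism and the maps $\mu_r$ are jointly injective. Homogeneous lifts of the free generators of $\BV$ are then free generators of $\CW$.
\end{proof}

\noindent We denote these lifts by $J^{(m)}(a)$ and $\phi^{(m)}$. Modulo terms of degree less than $m$ in the fields $\phi_p$, they satisfy:
\begin{equation}
\label{eqn:leading}
\mu_r(J^{(m)}(a)) = \sum_p \phi_p^m J_p(a), \qquad \mu_r(\phi^{(m)}) = \sum_p \phi_p^m
\end{equation}

\subsection{} Let $\wU_1 \supset \wU$ be the space of series in $U(\ft)$, defined as in Subsection \ref{sub:series}, which have degree at most $1$ in $u$. It acts on every $\CW$--module by means of $\CJ$.

\begin{lemma}
\label{lem:faithful}
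An element of $\wU_1$ which acts by zero on all $\CW$--modules is zero.
\end{lemma}

\begin{proof} By Subsection \ref{sub:twisted}, the part of highest degree in $u$ acts by zero on all the modules \eqref{eqn:tensor}. The proof of Lemma \ref{lem:separation} applies to this part, since its monomials have bounded length. Indeed, regard the coefficients $f_n$ as variables of degree $n$. Then the image of the symbol splits into finite sums, according to the degrees in the $d$ tensor factors, and each of these sums vanishes separately.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}] We have seen that $\Phi$ is injective and has dense image. By density, the pull-back functor is fully faithful. It remains to show that any positive energy $Y$--module $M$ comes from a $\CW$--module.

For $y \in \ft_1$, choose a lift $\tilde{y} \in Y_{\leq 1}$ which is linear in $y$ and preserves weights. We take it to be a linear combination of iterated commutators of one generator $x^\pm_{i,1}$ with elements of $\hg$, and we lift $x_i^\pm u$ to $x^\pm_{i,1}$. Then $\CJ(y) = \Phi(\tilde{y}) + w(y)$ for a certain $w(y) \in \wU$. Define the operators:
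$$
\CJ_M(y) = \tilde{y} + w(y)
$$
on $M$. The same formula makes sense on $\CW$--modules, where it gives back $\CJ(y)$.

For $x \in \hg$, the difference $[x,\tilde{y}] - \widetilde{[x,y]}$ lies in $Y_{\leq 0} = U(\hg)$. Hence $[x,\CJ_M(y)] - \CJ_M([x,y])$ is the action of an element of $\wU$ which does not depend on $M$. This element vanishes on $\CW$--modules, so it is zero by Lemma \ref{lem:faithful}. Thus $\CJ_M$ is a map of $\hg$--modules, and $\wU_1$ acts on $M$.

Next, suppose that a finite sum $\sum [y_i,y_i']$ vanishes in $\ft$, where $y_i,y_i' \in \ft_1$. Then $\sum [\tilde{y}_i,\tilde{y}_i']$ lies in $Y_{\leq 1} = U(\hg) + U(\hg) \tilde{\ft}_1$. Substituting $\tilde{y} = \CJ_M(y) - w(y)$, we see that $\sum [\CJ_M(y_i),\CJ_M(y_i')]$ is the action of an element of $\wU_1$ which does not depend on $M$. By Lemma \ref{lem:faithful}, this element is determined by its action on $\CW$--modules.

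Now the forms $ut^{n-1}dt$ are central in $\ft$, and:
$$
[aut^m,but^n] = [a,b]u^2t^{m+n} + \frac {m-n}2 (a,b) u^2t^{m+n-1}dt
$$
The right-hand side is linear in $m$ for fixed $m+n$, and it is symmetric in $a,b$ if $[a,b] = 0$. So the previous paragraph applies to the mode forms of \eqref{eqn:rel 3}, of \eqref{eqn:rel 4}, and of the statement that $T(a)$ and $T(b)$ are local of order $4$. All of these therefore hold on $M$.

We conclude that the operators of $\hg$ and $\CJ_M(\ft_1)$ form mutually local fields on $M$, which satisfy the relations of Definition \ref{def:w}. By \cite{Li}, they make $M$ into a $\CW$--module. Its pull-back along $\Phi$ is the original $Y$--module, since $w(x_i^\pm u) = w_i^\pm$.
\end{proof}

\section{Instantons on ALE spaces}
\label{sec:agt}

\subsection{}
\label{sub:quiver}

In this Section, $\fg$ is simply-laced and $h = h^\vee$. Let $\CM(\bv,\bw)$ be the quiver varieties of the affine Dynkin diagram. They are acted on by the maximal torus of the framing group, and by the group $\BC^*$ which scales $\BC^2$. Set the weight of the symplectic form equal to $1$, and let $\BF$ be the field of rational functions in the remaining equivariant parameters. Let $H_\bw$ be the sum over $\bv$ of the equivariant homology groups of $\CM(\bv,\bw)$, with coefficients extended to $\BF$. We will use two known facts.

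\begin{enumerate}
\item The algebra $Y$ acts on $H_\bw$, and the summand $\bv$ has weight $\bw - \bv$ (\cite{V}). For $\bw = r\Lambda_0$, the class of the point $\CM(0,\bw)$ is a highest weight vector. Its Drinfeld polynomials are $P_i = 1$ for $i \neq 0$, and a polynomial $P_0$ whose roots are the $r$ framing parameters, in a suitable normalization.

\item The character of $H_{r\Lambda_0}$ is $\left( \operatorname{ch} L \cdot \prod_{n \geq 1} (1-e^{-n\delta})^{-1} \right)^r$. Indeed, quiver varieties have no odd cohomology (\cite{Nak 1}), so the character counts Euler characteristics. Localization for the framing torus reduces this count to the case $r=1$, for which see \cite{Nak 2}.
\end{enumerate}

\noindent Here the Drinfeld polynomials are defined by requiring that $1 + \sum_m h_{i,m}u^{-m-1}$ acts on the highest weight vector by $P_i(u+1)/P_i(u)$. Let $M$ be the right-hand side of \eqref{eqn:agt}, regarded as a module over the field $\BC(z_1,\dots,z_r)$. It has the character in (2).

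\begin{proposition}
\label{prop:irreducible}
The $Y$--module $M$ is irreducible. Its Drinfeld polynomials are $P_i = 1$ for $i \neq 0$ and $P_0(u) = \prod_p (u - z_p - \kappa_p)$, for certain constants $\kappa_p \in \BC$.
\end{proposition}

\begin{proof} By density, $Y$ and $\CW$ have the same submodules. Identify all the Fock modules with $\pi$, so that $M$ is obtained from $M_0 = (L \otimes \pi)^{\otimes r}$ by extension of scalars. Specialize $z_p = sc_p$, where the $c_p \in \BC$ are distinct. Consider the algebra generated over $\BC[s^{\pm 1}]$ by the modes of $\CW$. Let $\CR \subset \operatorname{End}(M_0)$ be the algebra of limits at $s = \infty$ of those of its elements which have a limit.

By \eqref{eqn:leading}, the operators $s^{-m}J^{(m)}(a)_n$ tend to $\sum_p c_p^m J_p(a)_n$. Hence $\CR$ contains all the modes $J_p(a)_n$, and every $\CR$--submodule of $M_0$ has the form $L^{\otimes r} \otimes F'$. For $n \neq 0$, the operators $s^{1-m}\phi^{(m)}_n$ tend to $m \sum_p c_p^{m-1} (\phi_p)_n$, plus an operator on $L^{\otimes r}$. Hence $F'$ is preserved by all the modes $(\phi_p)_n$. Since $\gamma \neq 0$, we conclude that $M_0$ is an irreducible $\CR$--module.

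Thus, for any weight space, finitely many elements of $\CR$ send the highest weight vector to a basis of this space. Similarly, finitely many elements of $\CR$ map this space to the highest weight line and separate its points. Both statements say that a determinant is non-zero, so they remain true before taking the limit. Therefore $M$ is irreducible.

Let $\eta$ be the highest weight vector. We have $P_i = 1$ for $i \neq 0$, because $r\Lambda_0 - \alpha_i$ is not a weight of $M$. The weight space $r\Lambda_0 - \alpha_0$ has dimension $r$, and it is spanned by the vectors $x^-_{0,m}\eta$. It carries an operator $\tau$ such that $\tau x^-_{0,m}\eta = x^-_{0,m+1}\eta$, namely $-\frac 12$ times the difference between $\tilde{h}_{0,1}$ and its eigenvalue on $\eta$.

By irreducibility, a polynomial in $\tau$ kills $x^-_{0,0}\eta$ if and only if it is divisible by the denominator of $P_0(u+1)/P_0(u)$. Since $\deg P_0 = r$, the characteristic polynomial of $\tau$ is $P_0$. By \eqref{eqn:triangular}, the operator $\tau$ is triangular in the basis obtained by applying $x_0^-$ to one tensor factor of $\eta$ at a time. The parameters enter $\tilde{h}_{0,1}$ only through $\sum_p z_p \cdot (h_0)_p$, so the diagonal entries of $\tau$ are $z_p + \kappa_p$, with $\kappa_p$ constant.
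\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}] The $Y$--module $H_\bw$ has positive energy, so it is a $\CW$--module by Theorem \ref{thm:2}. For $\bw = r\Lambda_0$, identify the framing parameters with the elements $z_p + \kappa_p$. By fact (1) and Proposition \ref{prop:irreducible}, the module $M$ is a subquotient of $H_{r\Lambda_0}$. The two have the same character by fact (2), which proves \eqref{eqn:agt}.

It remains to find the conformal vector. Every root of $\fg$ has inner product $-1$ with exactly $2h-4$ roots. Hence there are $\frac {\ell h(h-2)}6$ root subsystems of type $A_2$, and:
\begin{equation}
\label{eqn:gamma ade}
\gamma = - \frac {h(h-2)}{4(\ell-1)} = - \frac {|\Gamma|}4
\end{equation}
where the last equality is checked in each of the types $A$, $D$, $E$.

Write $J_p \cdot J_q = \sum_e J_p(e)J_q(e)$, and let us compute $\sum_e T(e)_{(1)}T(e)$ from \eqref{eqn:miura}. We use the identities:
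$$
\sum_{e,e'} [e,e'] \otimes [e,e'] = -2h \sum_e e \otimes e, \qquad \sum_e [[e,a],[e,b]] = -h[a,b]
$$
The first sum in \eqref{eqn:miura}, paired with itself, contributes:
$$
\sum_p \Big( \dim \fg \cdot (\phi_p^2 + 2\beta_p \partial \phi_p) + \gamma J_p \cdot J_p \Big)
$$
The first and second sums, paired in both orders, contribute:
$$
-2h \sum_{p < q} (q-p) J_p \cdot J_q
$$
The second sum, paired with itself, contributes:
$$
- \frac {h(r-1)}2 \sum_p J_p \cdot J_p + \sum_{p<q} \left( \frac {h^2}2 - h \big(r - 2(q-p)\big) \right) J_p \cdot J_q
$$
In the last formula, the coefficient $\frac {h^2}2$ comes from pairing $\Omega_{pq}$ with itself, and the coefficient $-h(r-2(q-p))$ from pairing two terms with exactly one index in common.

Add these three expressions, and use \eqref{eqn:gamma ade} and $\dim \fg = \ell(h+1)$. We obtain:
$$
\mu_r \left( \sum_e T(e)_{(1)}T(e) - \frac {h(h-2r)}4 \sum_e J(e)J(e) \right) = 2\gamma \dim \fg \cdot \omega
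$$
where:
$$
\omega = \sum_p \left( \frac {J_p \cdot J_p}{2(h+1)} + \frac {\phi_p^2}{2\gamma} + \frac {\beta_p}{\gamma} \partial \phi_p \right)
$$
Thus $\omega \in \CW_r$. It is a conformal vector of $(L \otimes \pi)^{\otimes r}$, of central charge:
$$
\sum_p \left(\ell + 1 - \frac {12\beta_p^2}{\gamma} \right) = r(\ell+1) - \frac {r^3-r}{\gamma}
$$
which equals \eqref{eqn:c} by \eqref{eqn:gamma ade}.
\end{proof}

\end{document}
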